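# On Néel Order in Weakly Coupled Spin-1/2 Heisenberg Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spin-1/2 Heisenberg chains are proved to order for arbitrarily weak inter-chain coupling $R$, with the moment $R^{1/2+o(1)}$ predicted by the renormalization group, for nearest-neighbour coupling in high dimension and for a class of spread-out power-law couplings in every dimension $d\ge2$. The upper bound on the moment holds for all bipartite couplings.

---

Thirty years ago Affleck and Halperin [1], refining Ref. [2], gave a renormalization group (RG) description of a quantum antiferromagnet whose inter-chain coupling $R$ tends to zero. We study this limit directly on the lattice, for spin 1/2 in $d\ge2$ space dimensions. The Hamiltonian is

$$H=\sum_{x,i}\vec S_{x,i}\cdot\vec S_{x+1,i}+R\sum_x\sum_{\{i,j\}}J_{ij}\,\vec S_{x,i}\cdot\vec S_{x,j}.\tag{1}$$

Here $x\in\mathbb Z_L$, $L$ is even, and $i\in\mathbb Z_L^{d-1}$ labels the $N=L^{d-1}$ chains. $J_{ij}$ is the periodization of $J(i-j)$, where $J\ge0$ is symmetric, sums to one, and is supported on the odd sites of $\mathbb Z^{d-1}$. Let $\mathcal M$ be the total staggered $S^z$. The two usual measures of ground-state order are

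$$m_0^2=\liminf_{L\to\infty}L^{-2d}\langle\mathcal M^2\rangle_H,\qquad m=\lim_{h\downarrow0}\limsup_{L\to\infty}L^{-d}\langle\mathcal M\rangle_{H-h\mathcal M},$$

and $m_0\le m$ [3].

In Ref. [1] the inter-chain coupling grows to order one at a length proportional to $1/R$. By then the order parameter has been rescaled by $R^{1/2}$. A moment of this size results if the effective $\sigma$-model coupling $g_2(0)$ is below the critical value $g_c$ of the higher-dimensional theory. The RG argument leaves that inequality undecided. Mean-field and one-loop calculations [4] and Monte Carlo data [5] have since supported it.

Proofs of Néel order [6], including the recent computer-assisted proof for the square lattice [7], do not reach this regime. The sum rules of Ref. [6] contain an integral that grows like $\ln(1/R)$, so they fail at small $R$ for every $d$ and $J$. A rigorous crossover law has appeared for the energy of coupled critical Ising chains [8], but we know of none for Heisenberg chains.

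This note goes beyond Ref. [1] in two respects. It proves the predicted upper bound on the moment for all the models (1). For a class of them it also proves order at every $R>0$, with a matching lower bound.

Let $G(r)=|\langle\vec S_0\cdot\vec S_r\rangle|$ for one infinite chain. Define the crossover length $\ell$ as the least positive integer with $R\ell^2G(\ell)\ge1$. Call $J$ *reflection positive* if, for each reflection $\vartheta$ of the transverse torus in planes between sites, $J$ is invariant and the matrix $J_{i,\vartheta j}$ is positive semidefinite on a half torus. Put

$$I(J)=\limsup_{L\to\infty}\frac1N\sum_{k\ne0}\frac{\max(\hat J(k),0)}{1-\hat J(k)}.$$

The use of such a quantity as a small parameter follows Ref. [9].

**Theorem.** *As $R\to0$, $\ell=R^{-1+o(1)}$ and $G(\ell)=R^{1+o(1)}$. There are positive constants $c,C,R_0,I_0$, independent of $d$ and $J$, with the following properties.*

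*(a) For every $J$ and $R\le R_0$, $m\le C\sqrt{G(\ell)}$.*

*(b) If $J$ is reflection positive and $I(J)\le I_0$, then $m_0>0$ for every $R>0$, and for $R\le R_0$*

$$c\sqrt{G(\ell)}\le m_0\le m\le C\sqrt{G(\ell)}.\tag{2}$$

*The hypothesis of (b) holds for nearest-neighbour coupling when $d$ is large. In any $d\ge2$ it holds for $J(i)\propto(\xi+|i|_1)^{-(d-1)-\varsigma}$ on odd sites, with $0<\varsigma<\min(2,d-1)$ and $\xi$ large. Neither $d$ nor $\xi$ depends on $R$.*

The main difficulty is that the staggered spin has scaling dimension exactly 1/2. Every scale below $\ell$ then contributes about equally to the second-order energy, and the sum hides the energy gained by ordering. We isolate this term in a loop representation and show that it is nearly deterministic. What remains forces coupled chains to align at scale $\ell$. The infrared bound is applied only to block spins of that size.

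We begin with the representation [10]. At inverse temperature $\beta$, each bond carries a Poisson process of links in imaginary time, with rate half its coupling. The links join the world lines into loops, and a configuration has weight 2 per loop. Giving each loop an independent random sign produces the staggered spin $\sigma_i(u)=\pm1$, where $u=(x,\tau)$. Since the lattice is bipartite, a new link splits a loop if both its ends lie on that loop, and merges two loops otherwise. We write $\mathbb E$ for expectation in this model, and $du$ or $|\cdot|$ for the measure $\sum_x\int d\tau$.

Let $\omega=(\omega_i)$ be the intra-chain links, and call the loops they form *chain loops*. Call the inter-chain links *bridges*, and the loops of the whole configuration *full loops*. A set $B$ of bridges is a multigraph whose vertices are chain loops. Let $s(B)$ be the number of splits as the bridges are added one by one. The number of loops changes by $2s(B)-|B|$, so $s$ does not depend on the order. It is increasing in $B$ and additive over connected components.

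Given $\omega$, the bridges are therefore a Poisson process of intensity $\lambda=\frac14RJ_{ij}\,du$, reweighted by $4^{s(B)}$. Up to a constant factor the partition function is

$$Z=\mathsf E\,W,\qquad W(\omega)=E_\lambda\,4^{s(B)},\tag{3}$$

where $\mathsf E$ refers to independent chains and $E_\lambda$ to the Poisson process. One more bridge multiplies the weight by at most 4. Hence, given $\omega$, $B$ is stochastically dominated by a Poisson process of intensity $4\lambda$ [11].

Throughout, $L$ and $\beta$ are large at fixed $R$. We put $V=L^d\beta$ and $v=V/\ell^2$. Constants $c,C$ never depend on $R,d,J,L,\beta$, and $\asymp$ means equality up to such constants. In estimates, distances below 1 are rounded up to 1.

The loops of one chain are the cluster boundaries of the critical continuous-time random-cluster model with cluster weight 4 [10]. On a torus the two weights differ by a bounded topological factor. We take $\mathsf E$ to be the product of the random-cluster measures. This changes the logarithms of the partition functions below by $O(N)=o(v)$, which we omit.

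Let $p(r)$ be the probability that the loop through a given point of an infinite chain reaches distance $r$. We need three facts.

1. *Mixing.* There is $\alpha\in(0,1]$ such that, for $r\ge C$ and $y\ge2$, conditioning outside a disc of radius $yr$ changes the probability of any event in the concentric disc of radius $r$ by a factor at most $1+Cy^{-\alpha}$, in either direction.
2. *Gluing of arms.* An annulus with radii $r<r'$ is crossed by a loop with probability at most $Cp(r')/p(r)$. Two points at distance $r$ lie on one loop with probability $\asymp p(r)^2$.
3. *Crossings.* The number of loop strands crossing an annulus with radii $r$ and $2r$ has an exponential tail, uniformly in $r\ge C$.

These are standard consequences of the box-crossing property, which says that rectangles of fixed shape are crossed with probability bounded away from 0 and 1, uniformly in their size and in boundary conditions at a comparable distance. For the continuous-time model that property is Theorem 1.5 of Ref. [12]. The deductions are published for discrete lattices [12–14]. They use only box crossing, duality, positive association and the Markov property, so they apply here, and we do not repeat them.

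By fact 2, $G(r)\asymp p(r)^2$. Up to a sublattice rotation, the ground state of the chain is the leading eigenvector of the six-vertex transfer matrix with weights $(1,1,2)$ [15]. Thus $G(r)$ is also proportional to the probability that two points of a row lie on one loop in the square-lattice model with cluster weight 4. It follows that $p(r)$ is comparable to the two-arm probability of that model. Between scales $r$ and $r'$ the latter is $(r/r')^{1/2+o(1)}$ as $r'/r\to\infty$ [14]. So for every $\eta>0$, with constants depending on $\eta$,

$$c\,(r/r')^{1/2+\eta}\le p(r')/p(r)\le C\,(r/r')^{1/2-\eta}\qquad(1\le r\le r').\tag{4}$$

This proves the first sentence of the theorem. From now on $\eta=\alpha/100$. The running coupling

$$\epsilon(r)=Rr^2p(r)^2$$

grows almost linearly in $r$, and $\epsilon(\ell)\asymp1$.

Mixing will often be used in the following form. Cut the $u$ plane into rectangular tiles $Q$ with sides between $r$ and $2r$. Let $F_Q^{ij}\ge0$ depend only on $\omega_i$ and $\omega_j$ within distance $Cr$ of $Q$. For $y\ge2$ there is $z\le Cy^2$ such that

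$$\ln\mathsf E\exp\sum_{Q,\{i,j\}}J_{ij}F^{ij}_Q\le\frac1z\sum_{Q,\{i,j\}}J_{ij}\ln\Big[1+(1+Cy^{-\alpha})\,\mathsf E\big(e^{zF_Q^{ij}}-1\big)\Big].\tag{5}$$

Indeed, Finner's form of Hölder's inequality [16] separates the pairs $\{i,j\}$, because $\sum_jJ_{ij}=1$. The ordinary Hölder inequality separates $z$ families of tiles spaced $Cyr$ apart. Fact 1 then applies tile by tile within a family.

We can now identify the divergent term. Call a chain loop *$r$-large* if its diameter is at least $r$, and small otherwise. Call a set of bridges *$r$-admissible* if every vertex of degree one is large, and no component consists of two small loops joined by exactly two bridges. A union of admissible sets is admissible. So $B$ has a largest admissible subset, its *core* $K_r(B)$, which increases with $B$. For an intensity $\lambda'$ of total mass $|\lambda'|$, put

$$\Xi_r(\lambda')=\sum_{n\ge0}\frac1{n!}\,\lambda'^{\otimes n}\{\text{$r$-admissible $n$-tuples}\}.$$

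Then $E_{\lambda'}\,\theta^{|K_r|}\le\Xi_r(\theta\lambda')$ for $\theta\ge1$.

**Lemma 1.** *Let $\lambda'=\rho_{ij}(u)\,du$ with $\sum_j\sup_u\rho_{ij}\le\rho$. If $r\ge1$ and $\rho r^2p(r)^2\le c$, then*

$$\ln\mathsf E\,\Xi_r(\lambda')\le C|\lambda'|\,p(r)^2.$$

*If every bridge is required to have an end on a loop of diameter less than $\delta r$, where $1/r\le\delta<1$, the right side gains a factor $\delta^{1/4}$.*

*Proof.* We adapt the nearest-neighbour counting used for the Coulomb gas [17]. The distance between two bridges is their Euclidean distance in the $u$ plane if they share a chain, and is infinite otherwise. Ties have measure zero. Two bridges that are each other's nearest neighbours, at a distance $a<r$, form a *pair*. The other bridges are *singles*. Pairs and singles are *units*. For each unit let $t$ be the distance to the nearest other unit, truncated at $r$. For a pair, $a\le t$.

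For fixed bridges, the probability over $\omega$ that they are admissible is at most

$$\prod_{\text{singles}}Cp(t)^2\prod_{\text{pairs}}Cp(a)^3p(t).\tag{6}$$

To see this, note that the loop through any end is large or contains another end. For a single, both loops thus leave the disc of radius $t/10$ about the bridge. For a pair sharing one chain, two loops leave discs of radius $a/10$ and two leave discs of radius $t/10$.

For a pair sharing both chains, the loops through all four ends leave discs of radius $a/10$, which suffices if $t<100a$. If $t\ge100a$, the annulus with radii $3a$ and $t/10$ about one of the bridges is also crossed in one of the two chains. Otherwise the loops through these ends would be small and carry no other ends, contradicting admissibility. This crossing costs $Cp(t)/p(a)$. All the discs and annuli are separated as fact 1 requires, and (6) follows.

Let $\kappa(t)=\rho t^2p(t)^2$. Integrating the second bridge of a pair over $a\le t$ gives, by (4), at most $C\kappa(t)p(t)^2$. A pair therefore acts as a single with an extra small factor $C\kappa(t)$.

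Let each unit with $t<r$ point to its nearest unit. A component of this graph is either one unit with $t=r$, or two units pointing at each other with trees attached. Call these one or two units the root. A two-unit root contains a pair, since two singles pointing at each other would themselves be a pair.

Now sum over all such graphs, dropping all constraints except $a\le t\le r$. The sum is the exponential of the sum over connected graphs. The integrated weight of one unit pointing to a given unit is

$$w\le C\rho\int_{|u|\le r}p(|u|)^2du\le C\kappa(r).$$

For $w\le1/e$, the trees attached to a unit sum to at most the least solution of $T=e^{wT}$, which is at most $e$. The roots contribute at most

$$C|\lambda'|\Big[p(r)^2+\kappa(r)p(r)^2+\sum_{t=2^k\le2r}\kappa(t)^2p(t)^2\Big].$$

By (4) the last sum is dominated by $t\asymp r$. This proves the first claim.

Under the extra requirement every bridge has a neighbour within distance $\delta r$. Every root then contains a pair with $a\le\delta r$, for which we insert the factor $(\delta r/a)^{1/4}\ge1$. The integral over $a$ and the sum over $t$ are still dominated by their upper limits, and this gives the factor $\delta^{1/4}$. ∎

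Only double bridges between small loops were left out of Lemma 1. They play the part of the dipoles subtracted in the sine-Gordon model [18]. Let $r_1=\delta_1\ell$ and $r_0=\delta_0r_1$, where $\delta_0,\delta_1$ are small constants to be chosen and $R$ is small enough that $r_0$ is large. Call a bridge *heavy* if both its loops are $r_0$-large, and *light* otherwise. Write $B_0$ and $B_1$ for the light and heavy parts of $B$.

Let $n(B)$ count the pairs of chain loops, both of diameter less than $r_1$, that are joined by at least two bridges. Define

$$U=\ln E_\lambda4^{n(B)}=\sum_{\{\gamma,\gamma'\}}f(\lambda_{\gamma\gamma'}),\qquad \Delta=\ln E_{4\lambda}4^{|K_{r_1}(B)|}.$$

The sum is over pairs of loops of diameter less than $r_1$, $\lambda_{\gamma\gamma'}$ is the intensity of bridges between them, and $f(x)=\ln[4-3(1+x)e^{-x}]\le3\min(x,x^2)$. Define $W_0,U_0,\Delta_0$ and $Z_0=\mathsf EW_0$ in the same way, using light bridges only.

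**Lemma 2.** *We have $|\ln W-U|\le\Delta$ and $|\ln W_0-U_0|\le\Delta_0$. For small $\delta_1$,*

$$\ln\mathsf Ee^{4\Delta}\le C(\delta_1)v,\qquad\ln\mathsf Ee^{4\Delta_0}\le C(\delta_1)\delta_0^{1/4}v,\tag{7}$$

$$\ln\mathsf Ee^{4(U-\mathsf EU)}\le C\delta_1^{\alpha/8}v.\tag{8}$$

*The bound (8) also holds for $U_0$, uniformly in $\delta_0$.*

*Proof.* Repeatedly delete bridges that have a small end of degree one. This changes neither $s$ nor $n$. What remains is an admissible set together with isolated double bridges, each of which contributes 1 to both $s$ and $n$. Hence $|s-n|\le|K_{r_1}|$. The Poisson process reweighted by $4^n$ is dominated by that of intensity $4\lambda$, which gives the first two inequalities. Since $e^{4\Delta}\le\Xi_{r_1}(4^5\lambda)$, and likewise for light bridges, Lemma 1 gives (7).

For (8), write $U=\sum_rU_r$ over dyadic $r\le2r_1$. Here $U_r$ collects the pairs whose larger diameter is in $[r/2,r)$, or in $[0,1)$ when $r=1$. Assign each overlapping pair to the first tile of scale $r$ that meets its overlap. This gives $U_r=\sum J_{ij}F^{ij}_Q$ with $F^{ij}_Q$ local.

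Fix $Q,i,j$ and write $\epsilon=\epsilon(r)$. Between chains $i$ and $j$, within distance $Cr$ of $Q$, take the auxiliary intensity $\lambda'=c\,du/(r^2p(r)^2)$. Put

$$Y=\sum\ln\big(e^{\lambda'_{\gamma\gamma'}}-\lambda'_{\gamma\gamma'}\big),$$

summed over the pairs assigned to $Q$. Any set that puts either no bridge or at least two bridges on each of these pairs is $(r/2)$-admissible. So $\mathsf Ee^Y\le C$ by Lemma 1. (For $r=1$, $Y$ is bounded.)

We have $\ln(e^x-x)\ge c\min(x,x^2)$ and $\lambda_{\gamma\gamma'}=CJ_{ij}\epsilon\,\lambda'_{\gamma\gamma'}$. Therefore $F=F_Q^{ij}$ satisfies both $F\le C\epsilon Y$ and $F\le C\epsilon^2(Y+Y^2)$. It follows that

$$\mathsf EF\le C\epsilon^2,\qquad\mathsf E(e^{\theta F}-1-\theta F)\le C\theta^2\epsilon^4\quad\text{for }0\le\theta\le c/\epsilon.$$

Apply (5) to $4\epsilon^{-1/4}F$ with $y=\epsilon^{-1/4}$, so that $\theta=4z\epsilon^{-1/4}\le C\epsilon^{-3/4}$. The result is

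$$\epsilon^{1/4}\ln\mathsf E\exp\big[4\epsilon^{-1/4}(U_r-\mathsf EU_r)\big]\le C\frac V{r^2}\epsilon^{2+\alpha/4}\le C(r/\ell)^{\alpha/8}v.$$

For small $\delta_1$ we have $\sum_r\epsilon(r)^{1/4}\le1$, and Hölder's inequality over scales gives (8). The argument for $U_0$ is identical. ∎

We next show that the heavy bridges lower the free energy by a definite amount. Let $B_2$ be the set of bridges between $r_2$-large loops, where $r_2>\ell$. Let $\Lambda_2$ be their total intensity and $n_2$ the number of these loops. Counting loops gives $s(B_2)\ge(|B_2|-n_2)/2$.

The deletion procedure above, applied to $B_0$, leaves at least $n(B_0)-|K_{r_1}(B_0)|$ isolated double bridges. They share no vertex with $B_2$, so their contribution to $s$ adds to $s(B_2)$. Hence

$$\ln W\ge U_0-\Delta_0+\Lambda_2-n_2.$$

Facts 1 and 3 give $\mathsf E\Lambda_2\ge c\,\epsilon(r_2)V/r_2^2$ and $\mathsf En_2\le CV/r_2^2$. Fix $r_2/\ell$ so large that $\mathsf E(\Lambda_2-n_2)\ge V/r_2^2$. Then fix $\delta_1$, and after it $\delta_0$, so that the bound (8) and the second bound in (7) are each at most $V/r_2^2$. Jensen's and Hölder's inequalities give

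$$\ln Z\ge\mathsf EU_0+\tfrac34V/r_2^2,\qquad\ln Z_0\le\mathsf EU_0+\tfrac12V/r_2^2.$$

The divergent term cancels in $Z_0/Z=\mathbb E\,4^{-s_1}$, where $s_1=s(B)-s(B_0)$. By Jensen's inequality,

$$\mathbb Es_1\ge cv.\tag{9}$$

From here on $r_0\asymp r_1\asymp\ell$. Lemma 2 also gives $\ln Z\ge\mathsf EU-Cv$ and $\ln\mathsf EW^2\le2\mathsf EU+Cv$. By the Cauchy–Schwarz inequality, for any function $F(\omega)$,

$$\ln\mathbb Ee^F\le Cv+\tfrac12\ln\mathsf Ee^{2F}.\tag{10}$$

This is a precise version of the statement that the coupling is of order one at scale $\ell$.

*Proof of (a).* A staggered field $h$ multiplies the partition function by $\mathbb E\prod_\Gamma\cosh(h|\Gamma|/2)$, the product being over full loops. Let $\Phi_h=\prod_{\mathcal C}\cosh(h|\mathcal C|)$, where $\mathcal C$ runs over the components of the graph $B$ and $|\mathcal C|$ is the total length of the loops in $\mathcal C$. This increases with $B$, and $\Phi_{h/2}^2\le\Phi_h$. Domination and (10) give

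$$Z(h)/Z\le e^{Cv}\big(\mathsf EE_{4\lambda}\Phi_h\big)^{1/2}.$$

Give each chain $i$ an independent auxiliary chain $i^*$, joined to it with intensity $\lambda^*=R\,du$. Let $A^*$ be the set of $(u,i)$ for which $(u,i^*)$ is on an $r_1$-large loop. For $h=cRp(\ell)$, Jensen's inequality bounds $\Phi_h$ by the average of $\prod_{\mathcal C}\cosh(R|\mathcal C\cap A^*|)$ over the auxiliary chains.

Expand this product as an integral over sets of auxiliary bridges, with an even number on each $\mathcal C$. Such a set becomes admissible when we add a minimal subforest of $B$ joining its ends within each $\mathcal C$. Hence, by Lemma 1,

$$\mathsf EE_{4\lambda}\Phi_h\le\mathsf E\,\Xi_{r_1}(4\lambda+\lambda^*)\le e^{Cv}.$$

The field therefore lowers the ground-state energy by at most $C/\ell^2$ per site. Concavity in the field gives $m\le C/(h\ell^2)\le Cp(\ell)$. ∎

For the lower bound we must turn (9) into a statement about spins. Let $X$ be the intensity of possible heavy bridges whose two ends lie on the same full loop.

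**Lemma 3.** $\mathbb EX\ge cv$.

*Proof.* Let $\Lambda$ be the total intensity of heavy bridges. Every set of heavy bridges is $r_0$-admissible, so $e^{2\Lambda}\le\Xi_{r_0}(2\lambda)$. Lemma 1 and (10) give $\mathbb E\Lambda\le Cv$.

Condition on $\omega$ and $B_0$. For a finite set $D$ of heavy bridges, cut the loops of $(\omega,B_0)$ at the ends of $D$. Form the graph with the resulting pieces as vertices and $B_1\setminus D$ as edges. Let $c_D$ be its number of independent cycles. Let $X_D$ be the intensity of heavy bridges with both ends in one component.

For fixed $D$, add Poisson bridges at independent uniform times in $[0,1]$. Then $c_D$ increases by one at rate $X_D(t)$, and this rate is nondecreasing. For $b>1$ the process $b^{c_D(t)}\exp[-(b-1)\int_0^tX_D]$ is a martingale, so $E_\lambda[b^{c_D}e^{-bX_D}]\le1$. The Mecke formula for Poisson processes then gives

$$E_\lambda\sum_{D\subset B_1}b^{c_D}e^{-bX_D}\le e^\Lambda.$$

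The true conditional law of $B_1$ has density at most $4^{s_1}$ with respect to the Poisson law. So Jensen's inequality gives, for any random $D\subset B_1$,

$$\ln b\;\mathbb Ec_D\le b\,\mathbb EX_D+\ln4\;\mathbb Es_1+\mathbb E\Lambda.\tag{11}$$

Call a bridge *separating* if its upper and lower sides lie on different full loops, and let $D$ be the set of separating heavy bridges. These are exactly the heavy bridges whose insertion splits a loop, so the Mecke formula gives $\mathbb E|D|=4\mathbb EX$. At a non-separating bridge all four adjacent segments lie on one full loop. Each component of our graph thus lies in one full loop, and $X_D\le X$.

Finally $s_1\le c_\emptyset\le c_D+3|D|$. The first inequality holds because a split closes a cycle. The second holds because deleting an edge, or making one cut, destroys at most one independent cycle. Substituting in (11),

$$\ln(b/4)\,\mathbb Es_1\le(b+12\ln b)\,\mathbb EX+Cv.$$

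Take $b$ large and use (9). ∎

Lemma 3 concerns coinciding points of two chains. We now pass to the block spins $\phi_i=|Q|^{-1}\int_Q\sigma_i(u)\,du$.

**Lemma 4.** *For every $d$ and $J$, and $R\le R_0$, there is a rectangle $Q$ with $|Q|\asymp\ell^2$ such that*

$$\frac1N\sum_{i,j}J_{ij}\,\mathbb E\,\phi_i\phi_j\ge c\,p(\ell)^2.\tag{12}$$

*Proof.* Use tiles with sides between $r_0/40$ and $r_0/20$. Let $\overline{\mathbb E}$ and $\overline{\mathbb P}$ include a uniform choice of the tile $Q$ and a choice of $\{i,j\}$ with weight $J_{ij}$. For local $F\ge0$ and $\theta>0$, (5) and (10) give

$$\overline{\mathbb E}F\le\frac C\theta\Big(1+\max_{Q,i,j}\ln\mathsf Ee^{\theta F}\Big).\tag{13}$$

In particular, local events that are sufficiently unlikely for independent chains are unlikely under $\overline{\mathbb P}$.

Let $A_i\subset Q$ be the set of points on $r_0$-large loops of chain $i$, and put $\Lambda_Q=R|A_i\cap A_j|$. Let $X_Q\le\Lambda_Q$ be the part due to points $u$ for which $(u,i)$ and $(u,j)$ lie on one full loop. Lemma 3 says that $\overline{\mathbb E}X_Q\ge c$.

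For any fixed $\theta$, Lemma 1 at a small enough multiple of $r_0$ gives $\mathsf Ee^{2\theta\Lambda_Q}\le C(\theta)$. Apply (13) to $\Lambda_Q1_{\{\Lambda_Q>b\}}$, choosing first $\theta$ and then $b$ large. This shows that large values of $\Lambda_Q$ contribute little to $\overline{\mathbb E}X_Q$. Hence

$$\overline{\mathbb P}(X_Q\ge c)\ge c.\tag{14}$$

Consider the disc of radius $r_0/4$ about the centre of $Q$. Each $r_0$-large loop that meets $Q$ leaves this disc. So $A_i$ and $A_j$ are covered by strands in the disc, whose mean number is bounded by fact 3 and (13). Cut these strands at the ends of all separating bridges, light or heavy. This gives $k$ arcs, each contained in one full loop.

Each bridge used in the cutting lies on a cycle of $B$ through an $r_0$-large loop, so it belongs to $K_{r_0}(B)$. Domination, (10) and Lemma 1 give $\mathbb E|K_{r_0}|\le Cv$. Therefore $\overline{\mathbb E}k\le C$.

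Put $M=\ell^2p(\ell)$, and call a subarc of a strand *thin* if its measure in $Q$ is less than $\zeta M$. Let $T$ be the supremum of $R|\gamma\cap A_i\cap A_j|$ over all thin subarcs $\gamma$ in either chain. This is a local function of $\omega$.

To estimate it, divide each strand of chain $i$ into consecutive pieces $P$ of measure $\zeta M$ in $Q$, the last possibly smaller. A thin arc is covered by two pieces. By facts 1 and 2, two points $u,u'$ both lie in $A_j$ with probability at most $Cp(\ell)p(|u-u'|)$, and the same holds for $A_i$. Treating $|u-u'|>\zeta\ell$ and $|u-u'|\le\zeta\ell$ separately,

$$R^2\,\mathsf E\sum_P|P\cap A_j|^2\le CR^2p(\ell)\,p(\zeta\ell)\,\zeta M^2+C\epsilon(\ell)\,\epsilon(\zeta\ell)\le C\zeta^{1/3}.$$

Adding the same bound with $i$ and $j$ exchanged gives $\mathsf ET^2\le C\zeta^{1/3}$.

By (13), (14) and $\overline{\mathbb E}k\le C$, we can fix $\zeta$ so small that $\overline{\mathbb P}(X_Q>kT)\ge c$. On this event the thin arcs cannot account for $X_Q$. So some full loop has measure at least $\zeta M$ in $Q$ on each of the two chains. Since

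$$\mathbb E\,\phi_i\phi_j=|Q|^{-2}\,\mathbb E\sum_\Gamma|\Gamma\cap(Q\times\{i\})|\,|\Gamma\cap(Q\times\{j\})|,$$

(12) holds on average over tiles, and hence for one tile. Only finitely many fixed fractions of $\ell$ have been used, and we choose $R_0$ so that all of them are large. ∎

*Proof of (b).* Reflection positivity enters only now. It bounds the static staggered susceptibility, at longitudinal wave vector $q$ and transverse wave vector $k$, by [6,19]

$$\chi(q,k)\le\frac{C}{1-\cos q+R(1-\hat J(k))}.\tag{15}$$

The imaginary-time correlation function of each mode is positive, so (15) holds at all Matsubara frequencies. Parseval's identity then gives, for any rectangle $Q$,

$$\frac1N\sum_{i,j}J_{ij}\,\mathbb E\,\phi_i\phi_j\le\mathbb E\Big(\frac1N\sum_i\phi_i\Big)^2+\frac{C\,(I(J)+o(1))}{R|Q|}.\tag{16}$$

By Jensen's inequality the first term on the right is at most $\mathbb E(N^{-1}\sum_i\sigma_i(0))^2=4L^{-d}\sum_q\mathcal S(q,0)$, where $\mathcal S$ is the equal-time structure factor. In the ground state, (15) and the double-commutator bound [6] give $\mathcal S(q,0)\le C\sqrt{1+R}/|q|$. The terms with $q\ne0$ therefore sum to $O(N^{-1}\ln L)$. The term $q=0$ is $4L^{-2d}\langle\mathcal M^2\rangle$.

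For $R\le R_0$ take $Q$ from Lemma 4. Then $1/(R|Q|)\asymp p(\ell)^2$, so

$$4m_0^2\ge\big(c-CI(J)\big)\,p(\ell)^2.$$

Together with (a), this proves (2) for small $I_0$.

For $R>R_0$, note that $\sum_jJ_{ij}\mathbb E\,\sigma_i(u)\sigma_j(u)$ is nondecreasing in $R$, by concavity of the free energy. By Lemma 3 at $R=R_0$, it is at least $c$. Let $Q$ be one site times a time interval of length $c'/R$. The probability that a link touches this interval on a given chain is at most $(2+R)c'/R$. For small $c'$ the left side of (16) is thus at least $c/2$, while $R|Q|=c'$. Again $m_0>0$ if $I_0$ is small.

It remains to check the examples. Nearest-neighbour coupling is reflection positive. For $d\ge4$ the Cauchy–Schwarz inequality gives $I^2\le\mathcal G(\mathcal G-1)$, where $\mathcal G$ is the Green function at the origin of simple random walk on $\mathbb Z^{d-1}$. This bound tends to zero as $d\to\infty$.

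The power law, before its restriction to odd sites, is a mixture of the kernels $e^{-a|i|_1}$ and so is reflection positive [9,19]. The restriction multiplies $J_{i,\vartheta j}$ by the indicator that $i$ and $j$ have the same parity, which preserves positive semidefiniteness. Keeping only the odd sites of a centred cube of side $C\max(\xi,1/|k|)$ in the sum $\sum_iJ(i)(1-\cos k\cdot i)$ gives $1-\hat J(k)\ge c\min(1,|\xi k|^\varsigma)$. Here and in the next line the constants may depend on $d$ and $\varsigma$. Hence

$$I(J)\le C\Big(\sum_iJ(i)^2\Big)^{1/2}+C\int_{|k|\le1/\xi}|\xi k|^{-\varsigma}\,d^{d-1}k\le C\xi^{-(d-1)/2},$$

which is below $I_0$ for large $\xi$. ∎

The proof has the same two stages as the RG argument of Ref. [1]. The factor $p(\ell)$ is the rescaling of the field during the one-dimensional stage. The condition $I(J)\le I_0$ takes the place of $g_2(0)<g_c$, and it involves only the microscopic couplings.

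Because (2) is accurate up to constants, it carries over any logarithmic correction in the single chain. Field theory predicts $G(r)\asymp\sqrt{\ln r}/r$ [20]. We have neither used nor proved this. If it is granted, (2) becomes $m\asymp\sqrt{R\ln(1/R)}$. A logarithmic enhancement was seen numerically on the square lattice in Ref. [5], where the fitted power of the logarithm was about 1/3.

The theorem has definite limits. We have not computed $I_0$, and the single-chain input is specific to spin 1/2. For nearest-neighbour coupling in $d=2$ or $3$, $I(J)$ is infinite. In those cases we have proved the upper bound (a) and the alignment (12) at the crossover length, but not long-range order.

In summary, the ordered moment of the coupled chains (1) is never larger than $R^{1/2+o(1)}$. For reflection positive couplings with small $I(J)$, which exist in every dimension $d\ge2$, the critical inter-chain coupling is zero and the moment has exactly this exponent.
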